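# Periodic orbits or linearization: the Rüssmann–Herman rigidity theorems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in any dimension, a Diophantine elliptic fixed point of a smooth symplectic map is either accumulated by periodic orbits or smoothly linearizable. No twist condition is assumed, and we find the optimal arithmetic conditions for this alternative. We also prove formal and analytic versions. The same method gives local rigidity of Diophantine rotations among Hamiltonian pseudo-rotations, for instance on $\mathbb{CP}^n$. It also shows that Diophantine ellipsoids are locally determined by their action spectrum.

## 1. Introduction

### 1.1 The problem and previous results

Herman [He] asked whether an area-preserving diffeomorphism of the disc with one periodic point and Diophantine rotation number is smoothly conjugate to a rotation. In dimension two, the local forms of this question have positive answers.

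* An analytic germ at a Brjuno elliptic fixed point is analytically linearizable unless periodic points accumulate at the fixed point (Rüssmann [Rü]).
* The same holds smoothly for Diophantine rotation numbers. Moreover, a Diophantine pseudo-rotation close to the corresponding rotation is smoothly conjugate to it (Herman; Fayad–Krikorian [FK1]). A semi-local improvement by Avila and Krikorian is described in [FK2].

We prove the two local rigidity theorems in all dimensions. To my knowledge, the best previous results in dimension greater than two are the following.

* The Birkhoff–Lewis theorem [BL, Mo] gives periodic orbits near an elliptic fixed point without low-order resonances, provided that the twist matrix is invertible.
* Analytic linearization or integrability holds under arithmetic conditions if the normal form is *assumed* to be completely degenerate [Rü, EFK1].
* The smooth planar proof rests on the existence of invariant curves without twist. The corresponding statement for invariant tori is false in higher dimension [EFK2, FS].
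* Floer theory gives strong restrictions on higher-dimensional pseudo-rotations [GG, CGGM], but no conjugacy theorem. Ergodic examples exist [Ka, LRS].

### 1.2 New results

Give $\mathbb C^n$ its standard symplectic form, and put $R_\alpha(z)=(e^{2\pi i\alpha_j}z_j)_j$ for $\alpha\in\mathbb R^n$. Let $\mathcal G_\alpha$ be the set of $C^\infty$ symplectic germs $f$ with $f(0)=0$ and $Df(0)=R_\alpha$. We say that $f$ has **small cycles** if every neighbourhood of $0$ contains a periodic orbit other than $\{0\}$.

Let $\Lambda=\{k\in\mathbb Z^n:k\cdot\alpha\in\mathbb Z\}$. We use three conditions on $\alpha$.

* **(P)** $\Lambda$ contains no nonzero vector whose entries are all nonnegative.
* **(D)** There are $\gamma,\tau>0$ with $\operatorname{dist}(k\cdot\alpha,\mathbb Z)\ge\gamma|k|^{-\tau}$ for all $k\in\mathbb Z^n\setminus\Lambda$.
* **(Br)** $\sum_j2^{-j}\log(1/\Omega_j)<\infty$, where $\Omega_j=\min\{\operatorname{dist}(k\cdot\alpha,\mathbb Z):k\notin\Lambda,\ |k|\le 2^j\}$.

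We call $\alpha$ *Diophantine* if $\Lambda=\{0\}$ and (D) holds. Diophantine vectors satisfy all three conditions.

**Theorem A.** *Let $\alpha$ satisfy* (P), *and let $f\in\mathcal G_\alpha$ have no small cycles.*

1. *The germ $f$ is formally linearizable.*
2. *If* (D) *holds, then $Z^{-1}fZ=R_\alpha$ for a $C^\infty$ symplectic germ $Z$.*
3. *If $f$ is real analytic and* (Br) *holds, then $Z^{-1}fZ=R_\alpha$ for a real analytic symplectic germ $Z$.*

By part 1, at a nonresonant elliptic point any nonlinear term in the Birkhoff normal form forces small cycles, however degenerate that term is. Part 2 also covers perturbations that are flat at the origin. Its hypotheses are optimal.

**Theorem B.** *Suppose that no $\alpha_j$ is rational. If* (P) *fails, some analytic $f\in\mathcal G_\alpha$ has no small cycles and is not formally linearizable. If* (D) *fails, some $f\in\mathcal G_\alpha$ has no small cycles and is not $C^1$-linearizable.*

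Applying Theorem A to a return map gives a global consequence with no smallness assumption.

**Corollary.** *A smooth symplectomorphism with finitely many periodic points is smoothly linearizable near each Diophantine elliptic periodic orbit. If it has such an orbit, it is neither ergodic nor topologically transitive.*

Next let $\mathbb T=\mathbb R^d/\mathbb Z^d$ act on a closed connected symplectic manifold $M$ by Hamiltonian maps $R_\theta$, with moment map $\mu$. Suppose that the action has finitely many fixed points, say $N$. Call a fixed point *extremal* if it is the unique minimum of some component $\xi_0\cdot\mu$.

**Theorem C.** *Let $\alpha\in\mathbb R^d$ be Diophantine and let $p$ be extremal. There are $\ell\in\mathbb N$ and a $C^\ell$-neighbourhood of $R_\alpha$ with the following property. Suppose that a smooth symplectomorphism $f$ in this neighbourhood has at most $N$ periodic points, and that $Df(x)$ is symplectically conjugate to $DR_\alpha(p)$ at some fixed point $x$. Then $f$ is conjugate to $R_\alpha$ by a $C^\infty$ symplectomorphism.*

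On a toric manifold every fixed point is extremal and $DR_\alpha(p)$ has simple eigenvalues. It is then enough that $f$ have the same eigenvalues at its fixed point near $p$. In particular, Theorem C answers the local form of Herman's question for pseudo-rotations of $\mathbb{CP}^n$.

For a contact form $\lambda$, let $\operatorname{Spec}(\lambda)$ be the set of periods of its closed Reeb orbits, including multiple covers.

**Theorem D.** *Let $\lambda_0$ be a contact form on a closed manifold $Y$. Suppose that its Reeb flow is $R_{t\alpha}$ for a smooth action of $\mathbb T$, where $|k\cdot\alpha|\ge\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$ and all $k\in\mathbb Z^d\setminus\{0\}$. There are $\ell$ and a $C^\ell$-neighbourhood of $\lambda_0$ in which every smooth form $\lambda$ with $\operatorname{Spec}(\lambda)\subset\operatorname{Spec}(\lambda_0)$ satisfies $Z^*\lambda=\lambda_0$ for some $C^\infty$ diffeomorphism $Z$.*

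This applies to almost every ellipsoid in $\mathbb R^{2n}$. It also applies to the geodesic flows of Katok's integrable Finsler metrics on spheres [Ka], for almost all parameters.

Theorems C and D are local. We do not settle Herman's global question, in which no closeness to a rotation is assumed.

### 1.3 Method

The starting point is the strategy of Eliasson, Fayad and Krikorian [EFK1], which builds on work of Herman and Moser. They conjugate to a fixed Diophantine frequency modulo a *counter term*, and then use an alternative. Either the counter term varies enough to produce invariant objects, or it is degenerate and is forced to vanish in some directions. In [EFK1] the objects are tori, and the vanishing comes from analyticity.

Here the objects are periodic orbits, and analyticity is replaced by an inequality. If there are no extra periodic orbits, the counter term of a perturbation of size $\varepsilon$ is $O(\varepsilon^{1+\sigma})$. To prove this, we take an iterate of length slightly less than $1/\varepsilon$ that is $C^1$-close to the identity. Its generating function is approximately a multiple of the counter term, plus a component of the moment map that we can prescribe. Critical points of this function are periodic points.

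Controlling a KAM obstruction by a dynamical hypothesis is also the principle of [DK]. The idea that a pseudo-rotation with small rotation number must be close to the identity appears in [AFLXZ, GG].

## 2. Generating functions and averaging

Constants $C,c>0$ may change from line to line. Unless stated otherwise, they depend only on the manifold, the action, $\alpha$, and the orders of the norms involved. We write $\|\cdot\|_k$ for the $C^k$ norm, put $R=R_\alpha$, and use the convention $\iota_{X_F}\omega=-dF$.

### 2.1 Three settings

**(I) Germs.** Here $M=\mathbb C^n$, $d=n$, $\mu=(\pi|z_j|^2)_j$, and (P) holds.

The real span of $\Lambda$ misses the standard simplex. Otherwise their intersection would contain a rational point, a multiple of which would violate (P). By separation there is a vector $w\perp\Lambda$ with all entries positive. Put
$$Q=w\cdot\mu,\qquad E_\rho=\{Q\le\rho^2\}.$$
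Norms are taken on the invariant ellipsoids $E_\rho$, and constants are uniform for $1/2\le\rho\le3$. Functions are normalized by $F(0)=0$. A function is *admissible* if its 2-jet at $0$ vanishes.

**(II) Closed manifolds.** Here $M$ is as in Theorem C. A generic component of $\mu$ is a Morse function with $N$ critical points, all of even index [At]. So $H^1(M;\mathbb R)=0$ and the Betti numbers of $M$ sum to $N$. Functions, including $\mu$, are normalized to have mean zero. All normalized functions are admissible.

**(III) Contact manifolds.** Here $M=(0,\infty)\times Y$ and $\omega=d(s\lambda_0)$. The action preserves $\lambda_0$, because $\mathbb R\alpha$ is dense in $\mathbb T$. Normalized, or admissible, functions are those homogeneous of degree one in $s$. In particular $H_0:=s=\alpha\cdot\mu$. All maps commute with dilations. Functions are measured on $Y=\{s=1\}$, and maps in a dilation-invariant metric.

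In all three settings, normalized functions satisfy $\|F\|_1\le C\|X_F\|_0$.

### 2.2 Generating functions

In (I), for $F$ small in $C^2$, define the symplectic map
$$\Phi(F):\ z-\tfrac12X_F(z)\longmapsto z+\tfrac12X_F(z).$$

In (II) and (III), choose an invariant metric and consider the chart $(x,v)\mapsto(\exp_x(-v/2),\exp_x(v/2))$ from $TM\cong T^*M$ to $M\times M$. It is symplectic along the zero section, for the form $(-\omega)\oplus\omega$. Moser's argument with the radial primitive corrects it to a Weinstein chart without changing its derivative there [MS]. The construction commutes with $\mathbb T$, and with dilations in (III). Let $\Phi(F)$ be the map whose graph corresponds to the graph of $X_F$.

Every symplectic map $C^1$-close to the identity is $\Phi(F)$ for a unique normalized $F$, and
$$R_\theta^{-1}\Phi(F)R_\theta=\Phi(F\circ R_\theta).$$
The fixed points of $\Phi(F)$ are the critical points of $F$. At such a point,
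$$D\Phi(F)=(I+\tfrac12DX_F)(I-\tfrac12DX_F)^{-1}.\tag{1}$$

Write $g(x)=\exp_xv_g(x)$ for a map $g$ near the identity. For maps $C^1$-close to the identity and $k\ge1$, Taylor's formula and the standard tame estimates for composition and inversion [Ha] give:

* **(G1)** $\|v_{\Phi(F)}\|_k\le C\|F\|_{k+1}$, $\ \|F\|_{k+1}\le C\|v_{\Phi(F)}\|_k$, and $\|v_{\Phi(F)}-X_F\|_0\le C\|F\|_2^2$.
* **(G2)** $\|v_{gg'}\|_k+\|v_{g^{-1}}\|_k\le C(\|v_g\|_k+\|v_{g'}\|_k)$.

We also need an estimate that is uniform in the number of factors.

* **(G3)** If $g=g_q\cdots g_1$ and $A=\sum\|v_{g_i}\|_1$ is small, then $\|v_g\|_1\le CA$ and $\|v_g-\sum v_{g_i}\|_0\le CA^2$.

Indeed, the successive images of a point stay within distance $A$ of it, hence in one coordinate chart. There $Dg$ is a product of matrices $I+O(\|v_{g_i}\|_1)$. The $i$-th displacement differs from the value of $v_{g_i}$ at the initial point by $O(A\|v_{g_i}\|_1)$. Summing proves (G3). The same argument applies to time-dependent flows, with integrals in place of sums.

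In (I), each of these operations decreases the radius $\rho$ by at most a constant times the total $C^0$ size of the displacements.

### 2.3 Iterates

An admissible $F$ defines a system. In (I) and (II) this is the map $f=R\,\Phi(F)$. In (III) it is the flow $f^t$ of $H_0+F$. A *time* $q$ is a positive integer in (I) and (II), and a positive real number in (III). Put, respectively,
$$\Sigma_qF=\sum_{j=0}^{q-1}F\circ R_{j\alpha}\qquad\text{or}\qquad\Sigma_qF=\int_0^qF\circ R_{t\alpha}\,dt.$$

**Lemma 1.** *Suppose that $q\alpha\equiv\xi\pmod{\mathbb Z^d}$ and that $A=|\xi|+q\|F\|_2$ is small. Then $f^q=\Phi(S)$, where*
$$\|S\|_2\le CA,\qquad\|S-\xi\cdot\mu-\Sigma_qF\|_1\le CA^2.$$
*In* (I) *the radius decreases by at most $CA$.*

*Proof.* For maps,
$$f^q=R_\xi\,\Phi(F\circ R^{q-1})\cdots\Phi(F\circ R)\,\Phi(F).$$
For flows, $f^q=R_\xi\psi^q$, where $\psi^t$ is generated by $F\circ R_{t\alpha}$. The map $R_\xi$ is the time-one map of $\xi\cdot\mu$. Apply (G1) and (G3). ∎

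### 2.4 The counter term

Let $\Gamma\subset\mathbb T$ be the closure of the set of all $q\alpha$. In (II) and (III), $\Gamma=\mathbb T$. In (I), $\Gamma$ is the annihilator of $\Lambda$, so it contains the image of $\mathbb Rw$. The **counter term** of $F$ is its Haar average
$$\langle F\rangle=\int_\Gamma F\circ R_\theta\,d\theta.$$
Put $\mathcal DG=G\circ R-G$ for maps, and $\mathcal DG=dG(X_{H_0})$ for flows.

From here to the end of Section 5, assume (D) in setting (I). Fix an integer $\nu>\tau+d$.

The Fourier components of $F$ under $\mathbb T$ satisfy $\|F_k\|_r\le C|k|^{-\nu}\|F\|_{r+\nu}$ for $k\neq0$, by integration by parts. Divide the nonresonant components by $e^{2\pi ik\cdot\alpha}-1$, or by $2\pi ik\cdot\alpha$ for flows, and sum. This defines an operator $\mathcal L$ with
$$\mathcal{DL}F=F-\langle F\rangle,\qquad\|\mathcal LF\|_r\le C\|F\|_{r+\nu}.\tag{2}$$
Both $\mathcal L$ and $\langle\cdot\rangle$ preserve admissibility. Moreover,
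$$\Sigma_qF=q\langle F\rangle+(\mathcal LF)\circ R_{q\alpha}-\mathcal LF.\tag{3}$$

**Lemma 2.** *For $\theta\in\Gamma$ and $0<r<1/2$, every interval in $(0,\infty)$ of length $Cr^{-\nu-d}$ contains a time $q$ with $\operatorname{dist}(q\alpha,\theta)\le r$.*

*Proof.* Take $\chi\ge0$ on $\mathbb T$, supported in the $r$-ball about $\theta$, equal to $1$ on the $r/2$-ball, and with $\|\chi\|_\nu\le Cr^{-\nu}$. The group $\Gamma$ is covered by $Cr^{-d}$ translates of the latter ball by elements of $\Gamma$, so $\int_\Gamma\chi\ge cr^d$.

Apply (2) and (3) to the action of $\mathbb T$ on itself. The sum, or integral, of $\chi(q\alpha)$ over a time interval of length $L$ is then at least $cLr^d-Cr^{-\nu}$. This is positive for the stated length. ∎

## 3. A stable critical point

Let $\mathbb B$ be the closed unit ball of $\mathbb R^m$, with $m\ge2$. In this section constants depend only on $m$.

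We use Yomdin's quantitative Sard theorem [Yo, YC]: *if $P$ is a real polynomial and $e>0$, then the image under $P$ of $\{|y|\le1:|\nabla P(y)|\le e\}$ is covered by a bounded number of intervals of length $e$. The bound depends only on the degree and the number of variables.*

**Lemma 3.** *Let $u\in C^\infty(\mathbb B)$ have vanishing 2-jet at $0$. Suppose that $\|u\|_{m+1}\le K$ and that $u(x_*)=1$ for some $x_*\in\partial\mathbb B$. Then there is $\kappa\in[1/4,CK]$ such that every smooth function $S$ with*
$$\|S-(u-\kappa|x|^2)\|_1\le cK^{-m}$$
*has a critical point in $\mathbb B\setminus\{0\}$.*

*Proof.* We use a mountain pass argument [AR], choosing $\kappa$ so that the pass cannot lie on the boundary. Note that $K\ge1$.

*Step 1: a regular boundary value.* Cover $\partial\mathbb B$ by $Cr^{1-m}$ coordinate balls of radius $r$, and rescale each to the unit ball. On each, $u$ differs from a polynomial of degree at most $m-1$ by at most $CKr^m$ in $C^1$.

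Consider the values of $u|_{\partial\mathbb B}$ at points where its gradient is at most $Kr^{m-1}$. By Yomdin's theorem, they are covered by $Cr^{1-m}$ intervals of length $CKr^m$. Enlarge each interval by $Kr^m$ on both sides. The total length is at most $CKr$, which is less than $1/2$ for $r=c/K$.

Hence there are $\beta\in[1/4,3/4]$ and $\eta_0\ge cK^{1-m}$ such that
$$x\in\partial\mathbb B,\quad|u(x)-\beta|\le\eta_0\quad\Longrightarrow\quad|\nabla(u|_{\partial\mathbb B})(x)|\ge\eta_0.\tag{4}$$

*Step 2: the choice of $\kappa$.* For a continuous function $V$ on $\mathbb B$, put
$$\mathfrak m(V)=\sup_\zeta\min_tV(\zeta(t)),$$
where $\zeta$ ranges over paths in $\mathbb B$ from $0$ to $x_*$. The functional $\mathfrak m$ is 1-Lipschitz for the uniform norm.

Let $V_\kappa=u+\kappa(1-|x|^2)$. Then $\mathfrak m(V_\kappa)\le V_\kappa(0)=\kappa$. For $\kappa\ge\sup|\nabla u|$ we have $V_\kappa\ge1$ on the segment $[0,x_*]$, so $\mathfrak m(V_\kappa)=1$. By continuity, some $\kappa\in[1/4,CK]$ satisfies $\mathfrak m(V_\kappa)=\beta$.

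On the sphere $|x|=r_0=c/K$,
$$V_\kappa\le\kappa-r_0^2/4+CKr_0^3\le\kappa-r_0^2/8.$$
Every path crosses this sphere. Therefore
$$V_\kappa(0)\ge\beta+cK^{-2},\qquad V_\kappa(x_*)\ge\beta+1/4.\tag{5}$$

*Step 3: deformation.* Put $V=S+\kappa$ and $\beta'=\mathfrak m(V)$. Then $|\beta'-\beta|\le\|V-V_\kappa\|_0$. Take the constant $c$ in the statement small enough. By (5), $V(0)$ and $V(x_*)$ exceed $\beta'$. Since $V_\kappa=u$ on $\partial\mathbb B$, (4) shows that $\beta'$ is a regular value of $V|_{\partial\mathbb B}$.

Suppose that $V$ has no critical point on the level $\beta'$. A partition of unity then gives a vector field $X$, tangent to $\partial\mathbb B$ and vanishing at $0$ and $x_*$, with $dV(X)\ge0$ everywhere and $dV(X)>0$ on that level. For small $e>0$, its time-one map sends $\{V\ge\beta'-e\}$ into $\{V\ge\beta'+e\}$. Applied to a nearly optimal path, this contradicts the definition of $\beta'$.

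So $V$ has a critical point on the level $\beta'$. It is not $0$, since $V(0)>\beta'$. ∎

## 4. The counter term is small

We say that an admissible $F$ has property **(H)** if the following holds in the respective setting.

* (I) On its domain, $f$ has no periodic orbit other than $\{0\}$.
* (II) The map $f$ has at most $N$ periodic points, and $Df(x)$ is symplectically conjugate to $DR(p)$ at some fixed point $x$.
* (III) Every period of the flow of $H_0+F$ is a period of the flow of $H_0$.

This property is preserved by symplectic conjugacy, and by restriction in (I).

Fix $b=\max(\nu+2,\dim M+1)$, and define $a>0$ by
$$2a(\nu+d)=\frac1{\tau+2}.$$

**Proposition 4.** *There are $\sigma\in(0,1]$ and $C,\varepsilon_*>0$ such that, if $F$ has property* (H) *and $\|F\|_b\le\varepsilon\le\varepsilon_*$, then*
$$\|\langle F\rangle\|_0\le C\varepsilon^{1+\sigma}.$$
*In* (I), *the hypothesis is on $E_\rho$ with $1\le\rho\le2$, and the conclusion is on $E_{\rho'}$ with $\rho'=\rho-\varepsilon^{a/2}$.*

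*Proof.* Put $h=\langle F\rangle$ and $q_0=\varepsilon^{a-1}$. Let $L=C\varepsilon^{-1/(\tau+2)}$ be the length given by Lemma 2 for $r=\varepsilon^{2a}$. Note that $L=o(\varepsilon^{-1/2})$ and $2a\le1/2$.

Suppose that
$$|q-q_0|\le\varepsilon^{-1/2},\qquad q\alpha\equiv\xi,\qquad|\xi|\le B\varepsilon^a,$$
with $B$ a fixed constant. By (2) and (3), $\|\Sigma_qF-q_0h\|_1\le C\varepsilon^{1/2}$. For small $\varepsilon$, Lemma 1 therefore gives
$$f^q=\Phi(S),\qquad\|S-\xi\cdot\mu-q_0h\|_1\le C_B\,\varepsilon^{2a}.\tag{6}$$
In (I) this holds on $E_{\rho'}$.

**Setting (I).** Let $m=2n$. Let $z_*$ maximize $|h|$ on $E_{\rho'}$, and put $\delta=h(z_*)$. We may assume $\delta\ne0$. Put $r=Q(z_*)^{1/2}\le2$, fix a linear map $U$ with $Q(Ux)=|x|^2$, and set
$$u(x)=h(rUx)/\delta,\qquad x\in\mathbb B.$$
Since $h$ is admissible, $\|u\|_{m+1}\le K:=C\varepsilon r^2/|\delta|$. Let $\kappa\le CK$ be given by Lemma 3, and put
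$$\xi_*=-q_0\,\delta\,\kappa\,r^{-2}\,w.$$
Then $|\xi_*|\le C\varepsilon^a$, and $\xi_*$ projects into $\Gamma$. Lemma 2 gives $q\in[q_0,q_0+L]$ with $q\alpha\equiv\xi$ and $|\xi-\xi_*|\le\varepsilon^{2a}$. By (6),
$$\Big\|\frac{S(rUx)}{q_0\delta}-\big(u-\kappa|x|^2\big)\Big\|_1\le\frac{C\varepsilon^{1+a}}{|\delta|}.$$
By (H), $S$ has no nonzero critical point. Lemma 3 therefore forces
$$C\varepsilon^{1+a}/|\delta|\ge cK^{-m}\ge c(|\delta|/\varepsilon)^m.$$
Thus $|\delta|\le C\varepsilon^{1+a/(m+1)}$.

**Setting (II).** The weights $k$ of the action at its fixed points are nonzero, so these points are nondegenerate fixed points of $R$. They persist as $N$ fixed points of $f$. By (H), $f$ has no other periodic points.

We first arrange that these points are nondegenerate for $f^q$. Since $DR$ is unitary at its fixed points, each eigenvalue of $Df$ at a fixed point is within $C\varepsilon$ of some $e^{\pm2\pi ik\cdot\alpha}$, with $k$ a weight. If the eigenvalue is a root of unity of order $l$, then $\gamma|lk|^{-\tau}\le Cl\varepsilon$. Hence
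$$l\ge c\,\varepsilon^{-1/(\tau+1)}\gg L.$$
There are at most $N'=N\dim M$ eigenvalues. Given any $\xi_*$, Lemma 2 gives $N'+1$ distinct times $q\in[q_0,q_0+2(N'+1)L]$ with $q\alpha$ within $\varepsilon^{2a}$ of $\xi_*$. Each order $l$ divides at most one of them.

So for one of these times, all fixed points of $f^q$ are nondegenerate. When $|\xi_*|\le\varepsilon^a$, the function $S$ in (6) is then a Morse function with exactly $N$ critical points. Since the Betti numbers sum to $N$, it is perfect. In particular it has exactly one local minimum and one local maximum.

Let $k_j$ be the weights at $p$. Since $p$ is extremal, $k_j\cdot\xi_0>0$ for all $j$. Apply the construction to $\xi_*=\pm C_1\varepsilon^{2a}\xi_0$, with $C_1$ large. We obtain times $q_\pm$, vectors $\xi_\pm$ and functions $S_\pm$ with
$$\pm k_j\cdot\xi_\pm>0,\qquad\|S_\pm-q_0h\|_0\le C\varepsilon^{2a}.$$

By (H), $Df^{q_\pm}(x)$ is symplectically conjugate to $DR_{\xi_\pm}(p)$. By (1), the quadratic part of $S_\pm$ at $x$ is therefore linearly equivalent to
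$$\sum_j\tan(\pi k_j\cdot\xi_\pm)\,|z_j|^2.$$
So $x$ is a local minimum of $S_+$ and a local maximum of $S_-$. By uniqueness, both extrema are global. It follows that $q_0|h-h(x)|\le C\varepsilon^{2a}$ on $M$. Since $h$ has mean zero, $\|h\|_0\le C\varepsilon^{1+a}$.

**Setting (III).** Choose $t_0\in[q_0,q_0+L]$ with $t_0\alpha\equiv\xi$ and $|\xi|\le\varepsilon^{2a}$. For $|t|\le2\varepsilon^a$, (6) gives $f^{t_0+t}=\Phi(S_t)$, where $S_t$ depends continuously on $t$ and
$$S_t=t+q_0h+O(\varepsilon^{2a})\quad\text{on }Y.$$
Since $|q_0h|\le\varepsilon^a$, there is such a $t$ with $\max_YS_t=0$. At a maximum point the derivatives along $Y$ vanish. By homogeneity, so does the derivative in $s$. Thus $t_0+t$ is a period of $H_0+F$.

By (H), $R_{\xi+t\alpha}$ has a fixed point. Its displacement is $tX_{H_0}+O(\varepsilon^{2a})$, and $X_{H_0}$ vanishes nowhere. So $|t|\le C\varepsilon^{2a}$, and hence $|q_0\max_Yh|\le C\varepsilon^{2a}$. The same argument applies to the minimum, giving $\|h\|_0\le C\varepsilon^{1+a}$. ∎

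## 5. Proof of Theorems A(2), C and D

### 5.1 One step

We use smoothing operators $\Pi_t$, $t\ge1$, on admissible functions. For $k\ge2$ and $r\ge0$ they satisfy
$$\|\Pi_tG\|_{k+r}\le Ct^r\|G\|_k,\qquad\|G-\Pi_tG\|_k\le Ct^{-r}\|G\|_{k+r}.$$
They are obtained from the usual smoothing operators [Ha]. In (I) one first applies an extension operator, then smooths, and then subtracts the Taylor polynomial of degree two at $0$. The subtracted term is bounded by the $C^2$ norm of the smoothing error, so the estimates survive. In (II) one subtracts the mean.

Let $F$ have property (H), with $\|F\|_b\le\varepsilon$ small. Put $G=\Pi_t\mathcal LF$. By (2), for $k\ge b$,
$$\|G\|_2\le C\varepsilon,\qquad\|G\|_{k+1}\le Ct^b\|F\|_k,\qquad\|G-\mathcal LF\|_2\le Ct^{b-k}\|F\|_k.$$

Conjugate the system by $\Phi(G)$. The new function $F^+$ is defined, for maps and flows respectively, by
$$\Phi(F^+)=\Phi(G\circ R)^{-1}\Phi(F)\Phi(G),\qquad H_0+F^+=(H_0+F)\circ\Phi(G).$$
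In (I) we restrict $F^+$ to $E_{\rho-\varepsilon^{a/2}}$. The function $F^+$ is admissible and has property (H).

Apply (G1)–(G3), and in (III) the identity $dH_0(X_G)=-\mathcal DG$ together with the tame composition estimate. We get
$$\|F^+-(F-\mathcal DG)\|_0\le C\varepsilon^2,\qquad\|F^+\|_k\le C(\|F\|_k+\|G\|_{k+1}).$$
Now $F-\mathcal DG=\langle F\rangle+\mathcal D(\mathcal LF-G)$. Proposition 4 therefore gives, for all $k\ge b$,
$$\|F^+\|_0\le C\varepsilon^{1+\sigma}+C_kt^{b-k}\|F\|_k,\qquad\|F^+\|_k\le C_kt^b\|F\|_k.\tag{7}$$

### 5.2 Iteration

Choose $\ell$ so large that
$$(1-2b/\ell)(1+\sigma)\ge1+3\sigma/4,\qquad\sigma(\ell-b)/(4b)\ge3.$$
Let $F_0$ have property (H), with $\|F_0\|_\ell\le\delta_0$. In (I), start on $E_2$. Put
$$\delta_{j+1}=\delta_j^{1+\sigma/2},\qquad t_j=\delta_j^{-\sigma/(4b)},$$
and let $F_{j+1}=F_j^+$, computed with $t=t_j$.

We claim that, if $\delta_0$ is small enough, then
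$$\|F_j\|_0\le\delta_j,\qquad\|F_j\|_\ell\le\delta_j^{-1}\qquad\text{for all }j.$$
Assume this at step $j$. Interpolation gives $\|F_j\|_b\le\varepsilon_j:=C\delta_j^{1-2b/\ell}$. By (7) with $k=\ell$,
$$\|F_{j+1}\|_0\le C\delta_j^{1+3\sigma/4}+C\delta_j^2\le\delta_{j+1},\qquad\|F_{j+1}\|_\ell\le C\delta_j^{-1-\sigma/4}\le\delta_{j+1}^{-1}.$$
In (I) the total loss of radius is $\sum\varepsilon_j^{a/2}<1/2$. This proves the claim.

For any fixed $k\ge b$, (7) also gives
$$\delta_{j+1}\|F_{j+1}\|_k\le C_k\delta_j^{\sigma/4}\cdot\delta_j\|F_j\|_k.$$
So $\delta_j\|F_j\|_k$ is bounded in $j$. Interpolating between the orders $0$ and $4k$ gives $\|F_j\|_k=O(\delta_j^{1/2})$ for every $k$. By (2), the functions $G_j=\Pi_{t_j}\mathcal LF_j$ satisfy the same bound.

Put $W_j=\Phi(G_0)\cdots\Phi(G_{j-1})$. By (G3), these maps stay $C^1$-close to the identity. By (G2), each of their $C^k$ norms grows at most exponentially in $j$. The $C^k$ distance from $W_j$ to $W_{j+1}$ is therefore at most an exponential in $j$ times $\delta_j^{1/2}$, which is summable.

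So $W_j$ converges in $C^\infty$ (on $E_1$ in setting (I)). The limit $Z$ is symplectic and $C^1$-close to the identity. Since $F_j\to0$, it satisfies
$$fZ=ZR\quad\text{in (I) and (II)},\qquad(H_0+F_0)\circ Z=H_0\quad\text{in (III)}.$$

### 5.3 Conclusion

*Theorem A(2).* Write $f=R\,\Phi(F)$ near $0$, with $F$ admissible. Replacing $f(z)$ by $f(rz)/r$ replaces $F(z)$ by $r^{-2}F(rz)$. This function has $C^\ell$ norm $O(r)$ on $E_2$. It has property (H) for small $r$, because $f$ has no small cycles. Apply §5.2 and scale back.

*Theorem C.* Write $f=R\,\Phi(F_0)$ and apply §5.2.

*Theorem D.* By Gray's theorem, at the cost of a fixed number of derivatives, we may assume $\lambda=\lambda_0/(1+F_0|_Y)$ with $F_0$ homogeneous and small. The level $\{H_0+F_0=1\}$, with the form $s\lambda_0$, is then a copy of $(Y,\lambda)$. The Hamiltonian flow on it is the Reeb flow, so (H) holds. The map $Z$ of §5.2 is symplectic and commutes with dilations, so it preserves $s\lambda_0$. It sends $\{H_0=1\}$ to $\{H_0+F_0=1\}$, which gives $Z^*\lambda=\lambda_0$. ∎

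## 6. The formal and analytic statements

**Proof of Theorem A(1).** We work in setting (I), without assuming (D). Suppose that $f=R\,\Phi(F)$ with $F=P+O(|z|^{l+1})$, where $P$ is homogeneous of degree $l\ge3$.

The operator $\mathcal D$ is diagonal on monomials in $z,\bar z$. So there is a real homogeneous polynomial $G$ with $\mathcal DG=P-\langle P\rangle$. Conjugating by $\Phi(G)$ replaces $P$ by $\langle P\rangle$, so we may assume $P\circ R=P$. We show that then $P=0$. Induction on $l$ will give a formal linearization.

Suppose that $\delta=P(z_*)\ne0$ for some $z_*\in\partial E_1$. Let $U$ be linear with $Q(Ux)=|x|^2$. Apply Lemma 3 to $u=P\circ U/\delta$ to obtain $\kappa$.

Fix a small $t>0$. The vector $-t\delta\kappa w$ projects into $\Gamma$, so there are times $q_i\to\infty$ with $q_i\alpha\to-t\delta\kappa w$ in $\mathbb T$. Define $r_i\to0$ by $q_ir_i^{l-2}=t$. The rescaled map $f_i(z)=f(r_iz)/r_i$ equals $R\,\Phi(F_i)$, where
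$$F_i=r_i^{l-2}\big(P+O(r_i)\big)\quad\text{in }C^2(E_2).$$
By Lemma 1 and the invariance of $P$, we have $f_i^{q_i}=\Phi(S_i)$ with
$$\frac{S_i\circ U}{t\delta}=u-\kappa|x|^2+O(t)+o(1)\quad\text{in }C^1(\mathbb B)\text{ as }i\to\infty.$$

Take $t$ small and then $i$ large. Lemma 3 gives a nonzero critical point of $S_i$. So $f$ has a nontrivial periodic orbit in $r_iE_2$ for all large $i$. These are small cycles, a contradiction. ∎

**Proof of Theorem A(3).** We use Rüssmann's theorem in the form given by Raissy [Rü, Ra]: *a formally linearizable holomorphic germ with diagonalizable linear part is holomorphically linearizable if its eigenvalues satisfy the reduced Brjuno condition.* This is the Brjuno condition with the zero divisors omitted. For the eigenvalues $e^{\pm2\pi i\alpha_j}$ it follows from (Br).

By part 1, the complexification of $f$ therefore equals $\Psi R\Psi^{-1}$, with $\Psi$ holomorphic. It remains to make the conjugacy real and symplectic.

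For $\theta\in\Gamma$, the map $g_\theta=\Psi R_\theta\Psi^{-1}$ is a locally uniform limit of iterates of $f$. So it is real and symplectic, and $Dg_\theta(0)=R_\theta$. The Bochner average
$$W=\int_\Gamma R_{-\theta}\,g_\theta\,d\theta$$
is real analytic, tangent to the identity, and satisfies $Wf=RW$.

The form $W_*\omega$ is analytic, $R$-invariant, and equal to $\omega$ at $0$. Moser's argument with the radial primitive gives an analytic germ that commutes with $R$ and carries $W_*\omega$ to $\omega$. Composing it with $W$ gives the required conjugacy. ∎

## 7. Proof of Theorem B

Since no $\alpha_j$ is rational, $0$ is the only periodic point of $R$.

**If (P) fails.** Take a nonzero $k\in\Lambda$ with nonnegative entries, and put $g(z)=z^{3k}$. Let $\varphi$ be the time-one map of $P=\operatorname{Re}g$, and let $f=R\varphi\in\mathcal G_\alpha$. The function $g$ is $R$-invariant, so $R$ commutes with $\varphi$.

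Along the flow of $P$ we have $\dot z_j=i\,\overline{\partial_jg}$, so $\dot g=i\sum|\partial_jg|^2$. Hence $\operatorname{Im}g\circ f\ge\operatorname{Im}g$, with equality only at equilibria of $P$. A periodic orbit of $f$ is therefore a periodic orbit of $R$, and so equals $\{0\}$.

On the other hand,
$$f^q=R^q(\mathrm{id}+qX_P+\text{higher-order terms}).$$
These jets are unbounded in $q$. If $f$ were formally linearizable, its iterates would have bounded jets of each order.

**If (D) fails.** We use conjugations in the spirit of Anosov and Katok [AK]. There is a sequence of vectors $k$, with $|k|\to\infty$, along which $e_k=\operatorname{dist}(k\cdot\alpha,\mathbb Z)$ is positive and decays faster than every power of $|k|$. We use the coordinates $I_j=\pi|z_j|^2$ and $\theta_j=\arg z_j/2\pi$.

Fix an open ball $V$ with closure in $(0,\infty)^n$. Take $\chi\in C_c^\infty(V)$ equal to $1$ near a point $I_*$, and fix $A>0$. Let $\varphi_k$ be the time-one map of
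$$G_k=A|k|^{-2}\chi(I)\cos(2\pi k\cdot\theta),$$
and put $g_k=\varphi_k^{-1}R\varphi_k$.

The functions $G_k$ are bounded in $C^2$, and their higher norms grow polynomially in $|k|$. By Gronwall's inequality, the $C^r$ norms of their flows, and the sensitivity of these flows to changes of the Hamiltonian, are polynomially bounded too. Every $C^r$ norm of $G_k\circ R-G_k$ decays faster than every power of $|k|$. Hence $g_k\to R$ in $C^\infty$.

Choose $q=q(k)$ with $qk\cdot\alpha$ within $e_k$ of $1/2$ modulo $1$. Then $G_k\circ R^q+G_k$ decays equally fast, so
$$R^{-q}g_k^q-\varphi_k^2\to0\quad\text{in }C^1.$$
At the fixed point $(I_*,0)$, the derivative of $\varphi_k^2$ is the shear
$$(\Delta I,\Delta\theta)\mapsto\big(\Delta I+8\pi^2A|k|^{-2}(k\cdot\Delta\theta)k,\ \Delta\theta\big).$$
Its norm is at least $8\pi^2A$.

Now take disjoint balls $V_j$ converging to $0$. For each $j$, choose $A$ large and then $k$ large. We obtain a conjugate $f_j$ of $R$, equal to $R$ outside $\{I\in V_j\}$, with
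$$\|f_j-R\|_j\le2^{-j},\qquad\sup_q\ \sup_{I\in V_j}|Df_j^q|\ge j.$$
The map $f=R+\sum_j(f_j-R)$ belongs to $\mathcal G_\alpha$ and has no nonzero periodic point. The derivatives of its iterates are unbounded in every neighbourhood of $0$, so it is not $C^1$-linearizable. ∎
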